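# The efficiency bound for sparse high-dimensional regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic efficiency bound for a coefficient, or any linear contrast, in $s$-sparse linear and generalized linear models with arbitrary well-conditioned design covariance. The bound is the largest maximum likelihood variance among submodels with of order $s^2$ variables. In general it is neither the diagonal entry of the inverse covariance nor the Cramér–Rao bound over $s$-sparse directions. We prove a convolution theorem and construct an estimator that attains the bound when $s\log p=o(\sqrt n)$. The covariance is unknown and its inverse need not be sparse. As a consequence, we obtain necessary and sufficient conditions for the desparsified lasso and its confidence intervals to be optimal.

## 1. Introduction

Confidence intervals of length $n^{-1/2}$ for a coefficient in a sparse regression with $p>n$ variables go back to Zhang and Zhang [21], van de Geer, Bühlmann, Ritov and Dezeure [18], and Javanmard and Montanari [12]. These methods remove the bias of the lasso. The usual limit is normal with variance $\Theta_{jj}$, where $\Theta$ is the inverse of the design covariance $\Sigma$. Much is known about when the rate $n^{-1/2}$ can be reached [2, 5, 13]. The best possible constant has remained unknown.

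In [18], the optimality of $\Theta_{jj}$ is argued by perturbing the parameter along the column $\Theta_j$. If this column has more than $s$ nonzero entries, the perturbed parameter leaves the $s$-sparse model. Perturbations that stay in the model give a smaller Cramér–Rao bound [11], and van de Geer [17] showed that variances below $\Theta_{jj}$ do occur. She matched upper and lower bounds in special cases and left general $\Sigma$ open.

We solve this problem for estimators whose limit law holds locally uniformly over sparse parameters. Let $V(k)$ be the largest least squares variance of the $j$th coefficient among submodels with $k$ variables. Then $\Theta_{jj}=V(p)$, and the Cramér–Rao bound corresponds to $k$ of order $s$. **The efficiency bound corresponds to $k$ of order $s^2$.** No logarithmic factor enters, and the same answer holds for logistic regression.

The lower bound rests on the fact that a random $s$-sparse vector can imitate a deterministic direction of $\ell_1$-norm $O(s)$. Unit vectors with $O(s^2)$ nonzero entries are such directions. For the upper bound we leave a small bias in the desparsifying step and then remove it by a second, nonlinear correction.

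### 1.1. Related work

The closest papers are those of Janková and van de Geer [11] and van de Geer [17]. Their lower bounds use deterministic directions inside the model. In [17], efficiency for the $s$-sparse model is established when a suitable approximation of $\Theta_j$ has $O(s)$ nonzero entries. The estimators there need a debiasing residual of smaller order than $1/(s\sqrt{\log p})$. We show that $1/s$ is the decisive scale. Example 2.1 exhibits a gap on each side of the earlier results.

The scale $s^2$ is familiar from minimax *rates* for linear functionals of sparse normal means [7, 8]. Xie and Huang [20] give rates for general contrasts in regression, up to logarithmic factors. These results do not identify efficiency constants.

We use several existing ideas. Our first correction is a version of the program in [12], and its dual is an $\ell_1$ modulus of continuity as in [1, 9]. Priors with matching moments go back to [15]. Our second correction is inspired by Fourier estimators for sparse mixtures [6, 14]. The last step of the lower bound is the classical characteristic function proof of Hájek's convolution theorem [10].

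### 1.2. Organization of the paper

Section 2 treats the linear model: it defines the bound, describes the estimator and states the results. Section 3 extends them to generalized linear models. All proofs are in Section 4.

## 2. High-dimensional linear models

Consider
$$Y=X\beta+\varepsilon,\qquad \varepsilon\sim\mathcal N_n(0,I),$$
where $X$ is independent of $\varepsilon$ and has i.i.d. rows $x_i$. Put $\Sigma=\mathbb E x_1^Tx_1$ and $\Theta=\Sigma^{-1}$. The parameter lies in $\mathcal B(s)=\{\beta\in\mathbb R^p:\|\beta\|_0\le s\}$. The target is $a^T\beta$ for a given unit vector $a$, for instance $a=e_j$. We localize at a point $\beta^0$. All these quantities may depend on $n$.

**(A1)** For a fixed $M$, we have $\mathbb E\exp\{(x_1v)^2/M\}\le2$ for all unit vectors $v$, and $\lambda_{\min}(\Sigma)\ge1/M$.

**(A2)** $p\ge n$, $s\to\infty$, $\|\beta^0\|_0\le s/2$, and $\epsilon_n:=s\log p/\sqrt n\to0$.

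### 2.1. The bound

For $k\ge1$ define
$$V_n(k)=\max_{|S|\le k}\,a_S^T(\Sigma_{SS})^{-1}a_S .$$
This function increases from $V_n(1)$ to $V_n(p)=a^T\Theta a\le M$. We assume that $V_n(Ks^2)$ converges for every rational $K>0$. Every subsequence has a further subsequence with this property. Let
$$\overline V=\lim_{K\to\infty}\lim_{n\to\infty}V_n(Ks^2),\qquad \underline V=\lim_{K\to0}\lim_{n\to\infty}V_n(Ks^2).$$

The local parameter sets are
$$\mathcal H_n(\varrho)=\{\beta\in\mathcal B(s):\ \|\beta-\beta^0\|_\infty\le\varrho/\sqrt n\}.$$
An estimator $\hat T_n$ is *regular with limit $L$* if $\sqrt n(\hat T_n-a^T\beta)$ converges weakly to $L$ along every sequence $\beta\in\mathcal H_n(\varrho)$, for every $\varrho$.

Fix $\alpha\in(0,1)$ and put $z=\Phi^{-1}(1-\alpha/2)$. Intervals $I_n$ are *locally honest* if, for every $\varrho$,
$$\liminf_n\inf_{\beta\in\mathcal H_n(\varrho)}\mathbb P_\beta(a^T\beta\in I_n)\ge1-\alpha .$$
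Their asymptotic length is
$$\operatorname{len}(I)=\lim_{\varrho\to\infty}\liminf_n\sup_{\beta\in\mathcal H_n(\varrho)}\mathbb E_\beta\min(\sqrt n|I_n|,\varrho).$$

### 2.2. The method: two corrections of the lasso

Choose $\kappa\to\infty$ with $\kappa^3\epsilon_n\to0$, and tuning parameters $0<K\le\kappa$ and $0<\omega\le1$.

*Step 1: pilot.* Set aside $\lceil n/\kappa\rceil$ observations. On them, compute the minimizer $\tilde\beta$ of the average negative log-likelihood plus $\lambda\|\beta\|_1$, with $\lambda=\kappa\sqrt{\log p/n}$.

This uses a vanishing fraction of the sample, so we keep the notation $n,X,Y$ for the remaining data. Put $A=X/\sqrt n$, $\hat\varepsilon=Y-X\tilde\beta$ and $D=I$. The matrix $D$ changes in Section 3.

*Step 2: linear correction.* Let $u\in\mathbb R^n$ minimize
$$(u^TDu)^{1/2}+Ks\,\|A^TDu-a\|_\infty\quad\text{subject to }n\|u\|_4^4\le\kappa. \tag{2.1}$$
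Put $\hat v=u^TDu$ and $r=A^TDu-a$. The estimator $a^T\tilde\beta+u^T\hat\varepsilon/\sqrt n$ has remainder $r^T(\beta-\tilde\beta)$. The usual bound on this remainder is $o(n^{-1/2})$ only if $K$ grows faster than $\sqrt{\log p}$. The next step estimates the remainder instead.

*Step 3: nonlinear correction.* Let $J=\{j:|r_j|>(\kappa^2s\sqrt{\log p})^{-1}\}$. For a matrix $U$ with columns $U_j\in\mathbb R^n$, $j\in J$, write $E=U^TDA-I_J$, where $I_J$ consists of the rows of $I_p$ indexed by $J$. Choose $U$ to minimize the convex criterion
$$\|U\|_{\rm op}+n^{1/4}\max_j\|U_j\|_4+\sqrt{\frac n{\log p}}\Big(\|E\|_\infty+\max_{\|v\|_0\le s,\ \|v\|_2\le1}\|r_J\circ Ev\|_2\Big). \tag{2.2}$$
Here $\circ$ is the entrywise product and $\|E\|_\infty$ is the largest absolute entry. For $j\in J$ put
$$W_j=\sqrt n\tilde\beta_j+U_j^T\hat\varepsilon,\qquad v_j=U_j^TDU_j,\qquad \omega_j=\omega\sqrt{Ks|r_j|},$$
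$$\hat\theta_j=W_j-e^{\omega_j^2v_j/2}\,\frac{\sin(\omega_jW_j)}{\omega_j}.$$
The final estimator is
$$\hat b=a^T\tilde\beta+\frac1{\sqrt n}\Big\{u^T\hat\varepsilon-\sum_{j\in J}r_j(\hat\theta_j-\sqrt n\tilde\beta_j)\Big\}.$$

As an estimator of $\sqrt n\beta_j$, the statistic $\hat\theta_j$ has bias of order at most $1/\omega_j$, whatever the size of $\beta_j$. When $\beta_j=0$, it has small variance and almost no bias. Thus only $s$ coordinates contribute appreciably to the bias of $\hat b$.

### 2.3. Optimality

Our main result consists of the following two theorems.

**Theorem 2.1 (Convolution theorem).** *Assume (A1) and (A2). The limit $L$ of any regular estimator satisfies*
$$L=\mathcal N(0,\overline V)*L'$$
*for some probability law $L'$. This holds even if the distribution of the design is known.*

**Theorem 2.2 (Attainment).** *Assume (A1) and (A2). Let $K\to\infty$ with $K\le\kappa$, and take $\omega=K^{-1/2}$. The following hold along every sequence $\beta\in\mathcal B(s)$.*

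*(a) If $\overline V>0$, which is automatic for $a=e_j$, then $\sqrt n(\hat b-a^T\beta)/\sqrt{\hat v}\Rightarrow\mathcal N(0,1)$.*

*(b) If $V_n(K^4s^2)\to\overline V$, which holds whenever $K$ diverges slowly enough, then $\hat v\to\overline V$ in probability and*
$$\sqrt n(\hat b-a^T\beta)\Rightarrow\mathcal N(0,\overline V).$$

In particular, the Wald interval $\hat b\pm z\sqrt{\hat v/n}$ is asymptotically honest over all of $\mathcal B(s)$ when $\overline V>0$. The next theorem compares it with arbitrary procedures.

**Theorem 2.3 (Intervals and tests).** *Assume (A1) and (A2).*

*(a) Every locally honest interval has $\operatorname{len}(I)\ge2z\sqrt{\underline V}$. Suppose further that $\underline V>0$ and that a test of $a^T\beta\le a^T\beta^0$ has asymptotic level $\alpha$ uniformly on each $\mathcal H_n(\varrho)$. For $t>0$ and large $\varrho$, its smallest power over $\{\beta\in\mathcal H_n(\varrho):a^T(\beta-\beta^0)\ge t/\sqrt n\}$ is at most*
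$$\Phi\big(t/\sqrt{\underline V}-\Phi^{-1}(1-\alpha)\big)+o(1).$$

*(b) If $\underline V<\overline V$, there is an interval that is asymptotically honest over $\mathcal B(s)$ and has $\operatorname{len}(I)<2z\sqrt{\overline V}$.*

Hence, for $\overline V>0$, the efficient Wald interval is minimax among all locally honest intervals if and only if $\underline V=\overline V$. This equality is the typical case. For a given $\Sigma$ and $K>1$, monotonicity shows that $V_n(Ks^2)-V_n(s^2/K)$ exceeds $\delta$ only for $\log s$ in a set of Lebesgue measure at most $(M/\delta)\log K$.

We can now settle the optimality of the desparsified lasso. Under the conditions of [18, Corollary 2.1], it is regular with limit $\mathcal N(0,\lim\Theta_{jj})$.

**Corollary 2.1.** *Assume (A1) and (A2), let $a=e_j$, and suppose $\Theta_{jj}$ converges. Let $t_n(k)$ be the Euclidean norm of $\Theta_j$ after deleting its $\lfloor k\rfloor$ largest entries in absolute value. For a regular estimator with limit $\mathcal N(0,\lim\Theta_{jj})$:*

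*(a) it is efficient if and only if $\lim_{K\to\infty}\limsup_n t_n(Ks^2)=0$;*

*(b) its Wald interval is minimax if and only if $t_n(Ks^2)\to0$ for every $K>0$.*

**Example 2.1.** Let the covariates $2,\dots,p$ be independent standard normal. Let the first be $\rho k^{-1/2}$ times the sum of the next $k$, plus independent $\mathcal N(0,1-\rho^2)$ noise, where $0<\rho<1$ is fixed. For $a=e_1$ and integer $N$,
$$V_n(N)=\big(1-\rho^2\min\{1,(N-1)/k\}\big)^{-1}.$$

| Size of $k$ | $\underline V$ | $\overline V$ |
|---|---|---|
| $k=o(s^2)$ | $1/(1-\rho^2)$ | $1/(1-\rho^2)$ |
| $k\asymp s^2$ | $1$ | $1/(1-\rho^2)$ |
| $k/s^2\to\infty$ | $1$ | $1$ |

For $s\ll k\ll s^2$, the Cramér–Rao bound over model directions tends to $1$, but no honest procedure reaches it. For $s^2\ll k\ll n/\log p$, the theory of [18] applies, and its intervals are too long by the factor $(1-\rho^2)^{-1/2}$. The improvement of [17] requires $k\gg s^2\log p$.

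With known Gaussian covariance, root-$n$ inference is possible at much larger sparsity [2, 13]. The bound stays the same.

**Theorem 2.4 (Known covariance).** *Let the rows of $X$ be $\mathcal N_p(0,\Sigma)$ with $\Sigma$ known. Assume (A1) and (A2), with $\epsilon_n\to0$ weakened to $s\log p=o(n)$. Then Theorems 2.1 and 2.3(a) hold. Moreover, some estimator has limit $\mathcal N(0,\overline V)$ along every sequence $\beta\in\mathcal B(s)$.*

### 2.4. Discussion of the assumptions

Our notion of regularity is stronger than that of [17], which involves only local directions of bounded Euclidean norm. It is weaker than the uniformity over $\mathcal B(s)$ proved in [18]. The lower bounds use only $s$-sparse perturbations of size $O(n^{-1/2})$ in each coordinate.

The estimator takes $s$ as an input, as it must, since the bound depends on $s$. How slowly $K$ must grow in Theorem 2.2(b) depends on the sequence $\Sigma$. Within the range $K\le\kappa$, the speed at which $K$ diverges affects efficiency but not coverage.

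The last term of (2.2) is the only one that is hard to compute. It can be omitted if $\kappa^4\epsilon_n\log p\to0$, which can be arranged when $s\log^2p=o(\sqrt n)$; see Remark 4.1. All steps are then convex programs of polynomial size.

We take the noise variance as known and do not treat bounded $s$. When $\underline V<\overline V$, we determine the bound for regular estimators but not the exact minimax length of nonregular intervals.

## 3. Generalized linear models

Let $(x_i,y_i)$ be i.i.d. Given $x_i$, let $y_i$ have density $\exp\{y\,x_i\beta-b(x_i\beta)\}$ with respect to a fixed measure. We assume:

**(B1)** The function $b$ is finite on $\mathbb R$, $b''>0$, and each derivative $b^{(k)}$ with $k\ge2$ is bounded.

This covers the linear model, logistic regression and binomial regression with a fixed number of trials. Define the information matrix
$$\Sigma_\beta=\mathbb E\,b''(x_1\beta)\,x_1^Tx_1 .$$
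In (A1) and in the definition of $V_n$, take $\Sigma=\Sigma_{\beta^0}$. In Section 2.2, take
$$\hat\varepsilon_i=y_i-b'(x_i\tilde\beta),\qquad D=\operatorname{diag}\{b''(x_i\tilde\beta)\}.$$

**Theorem 3.1.** *Under (A1), (A2) and (B1), Theorems 2.1–2.3 and Corollary 2.1 remain valid. The conclusions of Theorems 2.2 and 2.3(b) hold along all sequences $\beta\in\mathcal B(s)$ with $\|\beta-\beta^0\|_2\to0$. These include all sequences in $\mathcal H_n(\varrho)$.*

## 4. Proofs and materials needed

We work in the setting of Section 3, so the proofs of Theorems 2.1–2.3 also prove Theorem 3.1. Constants $c,C>0$ depend only on $M$ and $b$ unless stated otherwise. "With high probability" means with probability tending to one.

Given the covariates, the errors $\varepsilon_i=y_i-b'(x_i\beta)$ are independent, centered and uniformly sub-Gaussian, with variances $b''(x_i\beta)$. By (A1) and (B1),
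$$\|\Sigma_\beta\|_{\rm op}\le C,\qquad\|\Sigma_\beta-\Sigma_{\beta'}\|_{\rm op}\le C\|\beta-\beta'\|_2 . \tag{4.1}$$
If $S$ attains $V_n(k)$, the vector $h=V_n(k)^{-1/2}(\Sigma_{SS})^{-1}a_S$, extended by zeros, satisfies
$$h^T\Sigma h=1,\qquad a^Th=V_n(k)^{1/2},\qquad\|h\|_2\le\sqrt M,\qquad\|h\|_1\le\sqrt{Mk}. \tag{4.2}$$

### 4.1. Imitating a dense direction by sparse ones

Write $P_\theta$ for the law of the sample at the parameter $\beta^0+\theta/\sqrt n$.

**Lemma 4.1.** *Let $h^T\Sigma h=1$ and $\|h\|_1=O(s)$. Let $\gamma=\gamma_n$ satisfy $0<\gamma\le s^{1/20}$ and $\gamma\|h\|_1\le s/8$. There is a random vector $Z_0$ with the following property. For each integer $\ell\ge2$ there is a constant $C_\ell$ such that, for each fixed $\tau$ with $C_\ell|\tau|\le\gamma$, some random vector $Z_\tau$ (equal to $Z_0$ when $\tau=0$) satisfies:*

*(i) with high probability $\beta^0+Z_\tau/\sqrt n\in\mathcal H_n(2+\sqrt M|\tau|)$, and $a^TZ_\tau=\tau a^Th+o_{\mathbb P}(1)$;*

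*(ii) for large $n$, the mixture laws obey*
$$\|\mathbb EP_{Z_\tau}-\mathbb EP_{Z_0+\tau h}\|_1\le C_\ell|\tau|\,(|\tau|/\gamma)^{\ell/2}.$$

*Proof.* Write $h=f+g$, where $f$ retains the $\lceil\sqrt s\rceil$ largest entries of $h$ in absolute value. Then $\|g\|_\infty\le\sqrt M s^{-1/4}$.

Let $\pi$ be a polynomial with $\int_{-1}^1t^i\pi(t)\,dt=1\{i=1\}$ for $0\le i\le\ell$. For $\tau\ne0$ put
$$T^2=\frac{|\tau|}{\gamma}\max_{[-1,1]}|\pi|,\qquad\nu(t)=T^{-2}\pi(t/T)\,1\{|t|\le T\}.$$
If $C_\ell$ is large enough, then $T\le1$. Also $|\tau\nu|\le\gamma$, and $\int t^i\nu=1\{i=1\}$ for $0\le i\le\ell$. Thus the functional $\mathcal D\phi=\int\phi\nu-\phi'(0)$ annihilates polynomials of degree at most $\ell$. Since $\int|\nu|\le C_\ell/T$, Taylor's theorem gives
$$|\mathcal D\phi|\le C_\ell T^\ell\sup_{[-1,1]}|\phi^{(\ell+1)}|. \tag{4.3}$$

For $0\le\zeta\le1$, take a Poisson process on $\{1,\dots,p\}\times[-1,1]$ with the nonnegative intensity
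$$\gamma|g_j|+\zeta\tau g_j\nu(t).$$
Let $R_\zeta$ be the sum of $te_j$ over its points $(j,t)$. Set $Z_0=R_0$ and $Z_\tau=\tau f+R_1$. The law of $Z_0$ depends on neither $\ell$ nor $\tau$.

*Part (i).* Coordinate $j$ receives a Poisson number of points with mean $2\gamma|g_j|$. The total has mean at most $s/4$, so it is at most $s/3$ with high probability. As $\|\beta^0\|_0\le s/2$ and $\|f\|_0=o(s)$, the sparsity constraint follows.

The probability that some coordinate receives three or more points is at most $8\gamma^3\|g\|_\infty\|g\|_2^2\to0$. This gives the sup-norm bound. Finally, $a^TR_1$ has mean $\tau a^Tg$ and variance at most $2\gamma\|g\|_\infty\to0$.

*Part (ii).* Let $\psi$ be a statistic with $|\psi|\le1$, and put $F(\theta)=\int\psi\,dP_\theta$. The vector
$$\vartheta=\tau f+R_\zeta+(1-\zeta)\tau g$$
interpolates between $Z_0+\tau h$ and $Z_\tau$. The total Poisson intensity does not depend on $\zeta$. Differentiating the compound Poisson series term by term gives
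$$\frac{d}{d\zeta}\mathbb EF(\vartheta)=\tau\,\mathbb E\sum_jg_j\,\mathcal D\big[t\mapsto F(\vartheta+te_j)\big].$$
By the Cauchy–Schwarz inequality, it suffices to prove, uniformly in deterministic $\vartheta$, that
$$\int G_\vartheta^2\,dP_\vartheta\le C_\ell T^{2\ell},\qquad G_\vartheta=\sum_jg_j\,\mathcal D\Big[t\mapsto\frac{dP_{\vartheta+te_j}}{dP_\vartheta}\Big]. \tag{4.4}$$

The integral equals $\sum_{j,j'}g_jg_{j'}(\mathcal D\otimes\mathcal D)H_{jj'}$, where $H_{jj'}(t,t')$ is the inner product of the two likelihood ratios. Put $\beta=\beta^0+\vartheta/\sqrt n$, $\eta=x_1\beta$, $\xi=x_{1j}/\sqrt n$ and $\xi'=x_{1j'}/\sqrt n$. The exponential family form gives $H_{jj'}=\chi^n$, with $\chi=\mathbb Ee^q$ and
$$q(t,t')=\xi\xi'\int_0^t\!\int_0^{t'}b''(\eta+v\xi+v'\xi')\,dv'\,dv .$$

On $[-1,1]^2$ we have $|q|\le C|\xi\xi'|$. The partial derivatives of $q$ up to order $2\ell+2$ are bounded by $C_\ell|\xi\xi'|(1+|\xi|+|\xi'|)^{2\ell}$. By sub-Gaussianity, $\mathbb E(e^q-1-q)$ and its derivatives up to that order are $O(n^{-2})$. Since $b''$ is Lipschitz,
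$$\chi-1=tt'(\Sigma_\beta)_{jj'}/n+O(n^{-3/2}),$$
with the same error bound after differentiation. Moreover, $\partial_t^{\ell+1}\partial_{t'}^{\ell+1}\chi=O(n^{-2})$.

Now apply $\partial_t^{\ell+1}\partial_{t'}^{\ell+1}$ to $\chi^n$. The term containing a single derivative of $\chi$ is $O(1/n)$. A term containing $m\ge2$ derivatives of $\chi$ has a coefficient $O(n^m)$, and is therefore $O\{(|(\Sigma_\beta)_{jj'}|+n^{-1/2})^m\}$. Hence
$$\big|\partial_t^{\ell+1}\partial_{t'}^{\ell+1}H_{jj'}\big|\le C_\ell\big\{(\Sigma_\beta)_{jj'}^2+1/n\big\}. \tag{4.5}$$
By (4.1), the matrix with entries $(\Sigma_\beta)_{jj'}^2$ has bounded row sums, and so bounded operator norm. Applying (4.3) in each variable yields
$$\int G_\vartheta^2\,dP_\vartheta\le C_\ell T^{2\ell}\big(\|g\|_2^2+\|g\|_1^2/n\big).$$
This proves (4.4), because $\|g\|_1=O(s)=o(\sqrt n)$. ∎

Let $Q_\tau$ be the joint law of $Z_0$ and a sample drawn from $P_{Z_0+\tau h}$. We have $\|Z_0\|_2/\sqrt n\to0$ in probability. Conditionally on $Z_0$, a Taylor expansion, (4.1) and Lyapunov's theorem give, under $Q_\tau$,
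$$\log\frac{dQ_{\tau+t}}{dQ_\tau}=t\,\Xi_n-\frac{t^2}2+o_{\mathbb P}(1),\qquad\Xi_n=\frac1{\sqrt n}\sum_i(x_ih)\varepsilon_i\Rightarrow\mathcal N(0,1). \tag{4.6}$$
The remainder is uniform over bounded $t$.

### 4.2. Proof of Theorem 2.1

Fix a rational $K>0$. Take $h$ from (4.2) with $k=Ks^2$, and put $w=\lim a^Th$. Apply Lemma 4.1 with the constant $\gamma=1/(8\sqrt{MK})$.

Let $T_n=\sqrt n(\hat T_n-a^T\beta^0)$, and let $\hat L$ be the characteristic function of $L$. Regularity implies uniform convergence of the centered characteristic functions on each $\mathcal H_n(\varrho)$. By Lemma 4.1(i), under the mixture $\mathbb EP_{Z_\tau}$,
$$\mathbb Ee^{iyT_n}\to e^{iy\tau w}\hat L(y).$$
In particular, $T_n$ is tight under $Q_0$. Along a subsequence, $(T_n,\Xi_n)\Rightarrow(T,\Xi)$ under $Q_0$. By (4.6) and Le Cam's third lemma [19, Chapter 6],
$$\mathbb E_{Q_\tau}e^{iyT_n}\to\phi_y(\tau):=\mathbb E\,e^{iyT+\tau\Xi-\tau^2/2}.$$

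Lemma 4.1(ii) now shows that, for every $\ell$,
$$\phi_y(\tau)-e^{iy\tau w}\hat L(y)=O(|\tau|^{1+\ell/2})\qquad(\tau\to0).$$
The left side is entire in $\tau$ and does not depend on $\ell$. It therefore vanishes identically. Substituting $\tau=-iyw$ gives
$$\hat L(y)\,e^{w^2y^2/2}=\mathbb Ee^{iy(T-w\Xi)}.$$
As $K\to\infty$, we have $w^2\to\overline V$. By Lévy's continuity theorem, $\hat L(y)e^{\overline Vy^2/2}$ is a characteristic function. ∎

### 4.3. Proof of Theorem 2.3(a)

We may assume $w:=\sqrt{\underline V}>0$. Choose $k=o(s^2)$ with $V_n(k)\to\underline V$, and take $h$ from (4.2). Since $\|h\|_1=o(s)$, Lemma 4.1 applies with $\gamma\to\infty$. Thus the distance in (ii) tends to zero for every fixed $\tau$.

For tests, the level is at most $\alpha+o(1)$ under $Q_{-\delta}$, for any $\delta>0$. The smallest power is at most the power under $Q_{t/w+\delta}$ plus $o(1)$. The Neyman–Pearson lemma and (4.6) give the claim as $\delta\to0$.

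For intervals, let $\varphi$ be the standard normal density and put $\Gamma=1/\varphi(z)$. Fix $B,\delta>0$ and $\varrho\ge\max(2+\sqrt MB,\,w\Gamma)$. Pass to a subsequence attaining the lower limit in the definition of $\operatorname{len}(I)$ for this $\varrho$. Let $I'$ be $\sqrt n(I_n-a^T\beta^0)/w$, extended by $\delta$ at both ends. By Lemma 4.1, for $|\tau|\le B$,
$$\limsup_n\mathbb E_{Q_\tau}\big[\min(|I'|,\Gamma)+\Gamma\,1\{\tau\notin I'\}\big]\le\operatorname{len}(I)/w+2\delta+\Gamma\alpha. \tag{4.7}$$

Replace $I'$ by the empty set whenever $|I'|>\Gamma$. This does not increase the loss in (4.7). With $\Lambda_\tau=\int_{-B}^B(dQ_t/dQ_\tau)\,dt$, Fubini's theorem gives
$$\int_{-B}^B\mathbb E_{Q_\tau}|I'|\,d\tau\ge\int_{-B}^B\mathbb E_{Q_\tau}\big[\Lambda_\tau1\{\tau\in I'\}\big]\,d\tau .$$
The average loss over $[-B,B]$ is therefore at least the average of $\mathbb E_{Q_\tau}\min(\Gamma,\Lambda_\tau)$.

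By (4.6), $\Lambda_\tau$ converges in law to $\int_{-B-\tau}^{B-\tau}e^{t\Xi-t^2/2}dt$, with $\Xi$ standard normal. Letting $n\to\infty$ and then $B\to\infty$, that average tends to
$$\mathbb E\min\{\Gamma,1/\varphi(\Xi)\}=\int\min(\Gamma\varphi,1)=2z+\Gamma\alpha .$$
Compare with (4.7) and let $\delta\to0$. ∎

### 4.4. Bounds for the pilot and the two programs

From here on, $\beta\in\mathcal B(s)$ is any sequence with $\|\Sigma_\beta-\Sigma\|_{\rm op}\to0$. In the linear model this is no restriction. Let $S$ be the support of $\beta$, and put $d=\sqrt n(\beta-\tilde\beta)$. We assume that $K$ is bounded away from zero.

**Lemma 4.2.** *With high probability, $\|d\|_1\le C\kappa s\sqrt{\log p}$ and $\|d\|_2\le C\kappa\sqrt{s\log p}$.*

*Proof.* We follow the standard argument [4, Chapter 6]. On the pilot sample, Bernstein's inequality and a union bound give the following with high probability:

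- the gradient of the loss at $\beta$ has sup-norm at most $\lambda/2$;
- the Gram matrix and the Hessian at $\beta$ are entrywise within $C\sqrt{\kappa\log p/n}=o(1/s)$ of their means;
- all covariates are bounded by $C\sqrt{\log p}$.

Let $\|\delta\|_1\le C_1s\lambda$, and suppose the penalized criterion at $\beta+\delta$ does not exceed its value at $\beta$. If $\mathcal R(\delta)$ is the remainder of the loss after its linear term, then
$$\mathcal R(\delta)+\tfrac\lambda2\|\delta_{S^c}\|_1\le\tfrac{3\lambda}2\|\delta_S\|_1 .$$
Thus $\|\delta\|_1\le4\sqrt s\|\delta\|_2$. Also $\max_i|x_i\delta|\le CC_1\kappa\epsilon_n\to0$. Since $b''$ is Lipschitz, the entrywise bounds imply $\mathcal R(\delta)\ge c\|\delta\|_2^2$.

It follows that $\|\delta\|_2\le C\sqrt s\lambda$ and $\|\delta\|_1\le Cs\lambda$, with $C$ independent of $C_1$. Take $C_1>C$. By convexity, a minimizer exists and all minimizers satisfy these bounds. ∎

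We now condition on the pilot. The matrix $\tilde\Sigma=\Sigma_{\tilde\beta}$ converges to $\Sigma$ in operator norm, by (4.1).

**Lemma 4.3.** *With high probability:*

*(a) $\hat v^{1/2}+Ks\|r\|_\infty\le C$, and for every $k\ge1$ this sum is at most $V_n(k)^{1/2}+CKs/\sqrt k+o(1)$;*

*(b) $\|r_J\|_2\le C$ and $|J|=o(n/\log p)$;*

*(c) the minimum of (2.2) is at most $C$.*

*Proof.* (a) Convex duality gives
$$\max_{h^T\tilde\Sigma h\le1,\ \|h\|_1\le R}a^Th=\min_m\big\{(m^T\tilde\Sigma m)^{1/2}+R\|\tilde\Sigma m-a\|_\infty\big\}. \tag{4.8}$$
The common value is at most $C$. Retaining the $\lfloor k\rfloor$ largest entries of a feasible $h$ changes it by at most $R/\sqrt k$ in Euclidean norm. So the value is also at most $V_n(k)^{1/2}+CR/\sqrt k+o(1)$.

Take $R=Ks$ and a minimizer $m$, for which $\|m\|_2\le C$. Insert the candidate $Am$ in (2.1). With high probability it is feasible, and
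$$m^TA^TDAm=m^T\tilde\Sigma m+o(1),\qquad Ks\|(A^TDA-\tilde\Sigma)m\|_\infty\le C\kappa s\sqrt{\log p/n}\to0 .$$
This proves (a).

For (b) and (c) we use a standard uniform bound. Let $B,B'$ be fixed matrices of bounded operator norm, and let $D'$ be $D$ or $I$. With high probability, for all $k\le2n/\log p$ and all unit vectors $f,v$ with at most $k$ nonzero entries,
$$\big|f^TB\,(A^TD'A-\mathbb EA^TD'A)\,B'v\big|\le C\sqrt{k\log p/n}. \tag{4.9}$$
Indeed, for fixed $f,v$ the quantity inside the absolute value is an average of centered subexponential variables. Apply Bernstein's inequality and a union bound over $k$ and over at most $(9p)^{2k}$ pairs of points from $1/4$-nets.

(b) Let $J'\subseteq J$ with $|J'|\le n/\log p$. By (4.9) and (a),
$$\|r_{J'}\|_2\le\|D^{1/2}A_{J'}\|_{\rm op}\,\hat v^{1/2}+1\le C .$$
The definition of $J$ then gives $|J'|\le C\kappa^4s^2\log p=o(n/\log p)$. Hence $J$ itself satisfies both bounds.

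(c) Take the candidate $U=A(\tilde\Sigma^{-1})_{\cdot J}$. Then $E$ consists of the rows in $J$ of $\tilde\Sigma^{-1}(A^TDA-\tilde\Sigma)$. By (4.9), $\|U\|_{\rm op}\le C$ and $\|E\|_\infty\le C\sqrt{\log p/n}$.

For an $s$-sparse unit vector $v$, let $J_t=\{j\in J:r_j^2>t\}$. Again by (4.9),
$$\|r_J\circ Ev\|_2^2=\int_0^{\|r\|_\infty^2}\|(Ev)_{J_t}\|_2^2\,dt\le\frac{C\log p}n\big(\|r_J\|_2^2+s\|r\|_\infty^2\big)\le\frac{C\log p}n .$$

Finally, each column of $X\tilde\Sigma^{-1}$ has independent entries whose absolute values are stochastically dominated by $C(1+|\mathcal N(0,1)|)$. Gaussian concentration of the $\ell_4$-norm bounds the $\ell_4$-norms of all $p$ columns by $C(n^{1/4}+\sqrt{\log p})\le Cn^{1/4}$. ∎

### 4.5. Proof of Theorem 2.2

Let $\mathcal F$ be the $\sigma$-field generated by the pilot sample and all covariates.

**Lemma 4.4.** *We have*
$$\sqrt n(\hat b-a^T\beta)=u^T\varepsilon+\mathsf B+\mathsf R,$$
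*where $\mathsf B$ is $\mathcal F$-measurable and, with high probability,*
$$|\mathsf B|\le\frac C{K\omega}+o(1),\qquad\mathbb E(\mathsf R^2\mid\mathcal F)\le C\omega^4+o(1).$$
*The conditional characteristic function of $u^T\varepsilon$ is $\exp(-t^2\hat v/2)+o_{\mathbb P}(1)$ for each $t$.*

*Proof.* Write $\hat\varepsilon=\varepsilon+DAd+q$, where $|q_i|\le C(Ad)_i^2$. Since $d$ is independent of $A$, Lemma 4.2 and Chebyshev's inequality give, with high probability,
$$\|Ad\|_2\le C\kappa\sqrt{s\log p},\qquad\|q\|_2\le C\|d\|_2^2/\sqrt n\le C\kappa^2\epsilon_n .$$
We work on the $\mathcal F$-measurable event where these bounds and Lemmas 4.2 and 4.3 hold. All expectations below are conditional on $\mathcal F$.

With $\theta=\sqrt n\beta$, direct substitution gives
$$\sqrt n(\hat b-a^T\beta)=u^T\varepsilon+u^Tq+r_{J^c}^Td_{J^c}-F,\qquad F=\sum_{j\in J}r_j(\hat\theta_j-\theta_j).$$
Here $|u^Tq|\le C\kappa^{9/4}\epsilon_n\to0$ and $|r_{J^c}^Td_{J^c}|\le C/\kappa\to0$. It remains to bound the mean and variance of $F$.

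We have $W=\theta_J+\Delta+U^T\varepsilon$, with $\Delta=Ed+U^Tq$. By Lemma 4.3(c),
$$\|\Delta\|_\infty\le C\kappa^2\epsilon_n,\qquad\|\Delta\|_2\le C\kappa\sqrt{s\log p},\qquad\|r_J\circ\Delta\|_2\le C\kappa^2\epsilon_n/\sqrt s . \tag{4.10}$$
For the second bound, use $Ed=U^TDAd-d_J$. For the third, split $d$ into blocks of $s$ entries in decreasing order of magnitude. The Euclidean norms of the blocks sum to at most $\|d\|_2+\|d\|_1/\sqrt s$, and the last term of (2.2) applies to each block.

*The mean.* The variance $v_j^0$ of $U_j^T\varepsilon$ satisfies
$$|v_j-v_j^0|\le C\|U_j\|_4^2\|Ad\|_2\le C\kappa\sqrt{s\log p/n}. \tag{4.11}$$
Also $\sum_i|U_{ij}|^3\le Cn^{-1/2}$. Lindeberg's replacement argument therefore gives
$$\mathbb Ee^{itU_j^T\varepsilon}=e^{-t^2v_j^0/2}+O(|t|^3n^{-1/2}).$$
By Lemma 4.3(a), $\omega_j\le C\omega$. Hence
$$\mathbb E\hat\theta_j=\theta_j+\Delta_j-e^{\omega_j^2(v_j-v_j^0)/2}\,\frac{\sin\{\omega_j(\theta_j+\Delta_j)\}}{\omega_j}+O(n^{-1/2}).$$

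The $O(n^{-1/2})$ terms contribute at most $C\|r_J\|_1/\sqrt n\le C\sqrt{|J|/n}\to0$ to $\mathbb EF$. The coordinates in $J\cap S$ contribute at most
$$\sum_{j\in J\cap S}|r_j|\big(|\Delta_j|+C/\omega_j\big)\le o(1)+C/(K\omega).$$
For $j\notin S$ we have $\theta_j=0$. Using $|x-\sin x|\le|x|^3/6$, these coordinates contribute at most
$$C\sum_{j\in J}|r_j|\big(\omega_j^2|\Delta_j|^3+|v_j-v_j^0||\Delta_j|\big)\le CKs\|\Delta\|_\infty\|r_J\circ\Delta\|_2^2+C\kappa^2\epsilon_n . \tag{4.12}$$
By (4.10), the first term on the right is at most $C\kappa^7\epsilon_n^3\to0$. Thus $|\mathbb EF|\le C/(K\omega)+o(1)$.

*The variance.* Write $\hat\theta_j=\eta_j(W_j)$. Then
$$|\eta_j'(x)|\le C\min\{1,\omega^2(1+x^2)\},\qquad|\eta_j''(x)|\le C .$$
Regard $F$ as a function of $\varepsilon$, and put $G_i=\partial F/\partial\varepsilon_i$ and $c_i=\sum_{j\in J}|r_j|U_{ij}^2$. Let $F_i^0$ and $G_i^0$ be the values of $F$ and $G_i$ with $\varepsilon_i$ set to zero. They are independent of $\varepsilon_i$, and
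$$|F-F_i^0|\le|\varepsilon_iG_i^0|+Cc_i\varepsilon_i^2,\qquad|G_i-G_i^0|\le Cc_i|\varepsilon_i| .$$
The Efron–Stein inequality yields
$$\operatorname{Var}F\le C\sum_i(\mathbb EG_i^2+c_i^2)\le C\|U\|_{\rm op}^2\sum_{j\in J}r_j^2\,\mathbb E\eta_j'(W_j)^2+C\|r_J\|_1^2\max_j\|U_j\|_4^4 .$$
For $j\notin S$, the fourth moment of $W_j$ is bounded. Consequently,
$$\operatorname{Var}F\le C\omega^4+Cs\|r\|_\infty^2+C|J|/n=C\omega^4+o(1).$$

*The linear term.* The constraint in (2.1) gives $\sum_i|u_i|^3\le\kappa^{3/4}n^{-1/2}\to0$. As in (4.11), the variance of $u^T\varepsilon$ is $\hat v+o(1)$. Lindeberg's argument completes the proof. ∎

Now let $K\to\infty$ and $\omega=K^{-1/2}$. Then $\mathsf B+\mathsf R=o_{\mathbb P}(1)$. Lemma 4.3(a) with $k=K^4s^2$ gives
$$\hat v\le V_n(K^4s^2)+o_{\mathbb P}(1).$$
For the reverse inequality, take $h$ from (4.2) with $k=K's^2$ and $K'$ fixed. Then
$$V_n(K's^2)^{1/2}=u^TDAh-r^Th\le\hat v^{1/2}\{1+o_{\mathbb P}(1)\}+C\sqrt{K'}/K . \tag{4.13}$$
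Since $K'$ is arbitrary, $\hat v\ge\overline V-o_{\mathbb P}(1)$. Both parts of the theorem now follow from Lemma 4.4. ∎

**Remark 4.1.** The last term of (2.2) is used only for the third bound in (4.10). Without it, we still have $\|r_J\circ\Delta\|_2\le\|r\|_\infty\|\Delta\|_2$. The right side of (4.12) is then $O(\kappa^4\epsilon_n\log p)$, which justifies the simplification in Section 2.4.

### 4.6. Proofs of Theorem 2.3(b) and Corollary 2.1

Suppose $\underline V<\overline V$. Apply Lemma 4.3(a) with a small fixed rational $K=K_0$ and $k=K_0s^2$. The resulting weights $u_0$ satisfy $(u_0^TDu_0)^{1/2}\le\sqrt{\overline V}-2\eta$ with high probability, for some $\eta>0$.

For small fixed $t>0$, let $\hat b_0$ be the estimator with parameters $K_0$ and $\omega=t^{1/3}$. Let $\hat b$ be the efficient estimator of Theorem 2.2(b), using the same pilot. Put $\hat b_t=(1-t)\hat b+t\hat b_0$ and $u_t=(1-t)u+tu_0$. By Lemma 4.4,
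$$\sqrt n(\hat b_t-a^T\beta)=u_t^T\varepsilon+\mathsf B_t+\mathsf R_t,$$
$$|\mathsf B_t|\le Ct^{2/3}+o(1),\qquad\mathbb E(\mathsf R_t^2\mid\mathcal F)\le Ct^{10/3}+o(1).$$
Constants may now depend on $K_0,\eta,\overline V$ and $\alpha$, but not on $t$.

The vector $u_t$ satisfies the constraint in (2.1), so $u_t^T\varepsilon$ is conditionally asymptotically normal. By the triangle inequality, its standard deviation lies between $\sqrt{\overline V}/2$ and $\sqrt{\overline V}-2\eta t+o(1)$. Consider the interval
$$\hat b_t\pm n^{-1/2}\big\{z(\sqrt{\overline V}-\eta t)+t^{10/9}\big\}.$$
A two-sided normal tail probability is a smooth even function of the mean, so the shift $\mathsf B_t$ changes it by $O(\mathsf B_t^2)$. By Chebyshev's inequality, $|\mathsf R_t|>t^{10/9}$ has probability at most $Ct^{10/9}+o(1)$. The noncoverage probability is therefore at most
$$\alpha-ct+Ct^{4/3}+Ct^{10/9}+o(1).$$
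For small $t$, this is eventually below $\alpha$, and the asymptotic length is less than $2z\sqrt{\overline V}$. This proves Theorem 2.3(b).

For the corollary, use $V_n(k)=\max_{\|v\|_0\le k}(2v_j-v^T\Sigma v)$ and complete the square:
$$\Theta_{jj}-V_n(k)=\min_{\|v\|_0\le k}(v-\Theta_j)^T\Sigma(v-\Theta_j)\asymp t_n(k)^2 .$$
The conditions in (a) and (b) thus say that $\overline V=\lim\Theta_{jj}$ and $\underline V=\lim\Theta_{jj}$, respectively. Part (a) follows from Theorems 2.1 and 2.2. Sufficiency in (b) follows from Theorem 2.3(a). If $\underline V<\lim\Theta_{jj}$, then $\overline V<\lim\Theta_{jj}$ or $\underline V<\overline V$. A shorter interval is given by Theorem 2.2 in the first case and by Theorem 2.3(b) in the second. ∎

### 4.7. Proof of Theorem 2.4

In the linear model, the function $q$ in Lemma 4.1 equals $tt'\xi\xi'$. Hence $\chi-1=tt'\Sigma_{jj'}/n+O(n^{-2})$, with the same error after differentiation. Also $\partial_t^{\ell+1}\partial_{t'}^{\ell+1}\chi=O(n^{-3})$ for $\ell\ge2$. The term $1/n$ in (4.5) therefore improves to $1/n^2$, and Lemma 4.1 holds for $s=O(n)$. Since $\Sigma_\beta$ is constant, (4.6) also holds. The proofs of the lower bounds apply unchanged.

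For attainment, compute a lasso pilot on $o(n)$ observations, with their number of larger order than $s\log p$. With the usual tuning, $\delta=\beta-\tilde\beta$ satisfies $\|\delta\|_2=o_{\mathbb P}(1)$ uniformly on $\mathcal B(s)$. This follows from the lasso error bound of [3] and the restricted eigenvalue bound for Gaussian designs of [16].

Let $K\to\infty$ with $V_n(K^4s^2)\to\overline V$, and put $\omega=K^{-1/2}$. Let $m$ solve (4.8) for $\Sigma$ and $R=Ks$, and put $r=\Sigma m-a$. Then $\|r\|_2\le C$ and $\|r\|_\infty\le C/(Ks)$. The arguments of Lemma 4.3(a) and (4.13) give $m^T\Sigma m\to\overline V$. Define
$$W=\sqrt n\tilde\beta+\Theta A^T\hat\varepsilon,\qquad\sqrt n\,\hat b=a^TW+\sum_jr_j\frac{\sin(\omega W_j)}\omega .$$

Put $\sigma^2=1+\delta^T\Sigma\delta$. Regressing the Gaussian vector $\Theta x_i^T$ on $\hat\varepsilon_i=\varepsilon_i+x_i\delta$ gives $W=\sqrt n\beta+\Delta+\xi$, where
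$$\Delta=\sqrt n\Big(\frac{\|\hat\varepsilon\|_2^2}{n\sigma^2}-1\Big)\delta,\qquad\xi\mid\hat\varepsilon,\tilde\beta\ \sim\ \mathcal N_p\Big(0,\ \frac{\|\hat\varepsilon\|_2^2}n\Big(\Theta-\frac{\delta\delta^T}{\sigma^2}\Big)\Big).$$
Thus $\|\Delta\|_2=o_{\mathbb P}(1)$, and the conditional covariance of $\xi$ is $\Theta+o_{\mathbb P}(1)$ in operator norm. Only $s$ coordinates of $\beta$ are nonzero, so
$$\sqrt n(\hat b-a^T\beta)=(a+r)^T\xi+\sum_jr_j\Big\{\frac{\sin(\omega\xi_j)}\omega-\xi_j\Big\}+O\Big(\frac1{K\omega}\Big)+o_{\mathbb P}(1).$$
The sum has conditional mean zero by symmetry. By the Gaussian Poincaré inequality, its conditional variance is $O_{\mathbb P}(\omega^4)$. The first term is conditionally normal with variance $m^T\Sigma m+o_{\mathbb P}(1)$, which tends to $\overline V$. ∎
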